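\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\hgt}{{\rm h}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\heading}[2]{\vspace{5mm}\begin{center}#1 {\it #2}\end{center}\vspace{2mm}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}
\baselineskip=16pt

\begin{center}
{\bf The product of the primitive divisors of a Lucas or Lehmer number}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{3mm}

\begin{center}
{\it Abstract}
\end{center}

We show that for every $n>30$ the primitive divisors of the $n$-th element of
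any Lucas or Lehmer sequence, each taken once, have product at least
$\exp\left(\varphi(n)/(4\cdot10^{6}\log^{2}n)\right)$. Apart from the constant
and the factor $\log^{2}n$, this is best possible.

\begin{center}
\rule{5.0cm}{0.3mm}
\end{center}

\heading{1.}{Introduction}

Every Lucas or Lehmer number of index $n>30$ is known to have a primitive
divisor. Our subject is a quantitative form of this statement which is uniform
in the sequence and close to optimal.

Let $\al$ and $\be$ be complex numbers for which $(\al+\be)^{2}$ and $\al\be$
are coprime non-zero integers and $\gamma=\be/\al$ is not a root of unity. The
associated {\it Lehmer sequence} is given by
\[
u_{n}=\frac{\al^{n}-\be^{n}}{\al-\be}\quad(n\text{ odd}),\qquad
u_{n}=\frac{\al^{n}-\be^{n}}{\al^{2}-\be^{2}}\quad(n\text{ even}).
\]
When $\al+\be\in\bbZ$, the first formula, used for all $n$, gives a {\it Lucas
sequence}. A prime factor of $u_{n}$ is a {\it primitive divisor} if it does not
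divide $(\al-\be)^{2}u_{2}\cdots u_{n-1}$ in the Lucas case, or
$(\al^{2}-\be^{2})^{2}u_{3}\cdots u_{n-1}$ in the Lehmer case. We write $Q_{n}$
for the product of the distinct primitive divisors of $u_{n}$. We assume that
$|\al|\geq|\be|$ and denote the absolute logarithmic height of $\gamma$ by $h$.
Since $\gamma$ has degree at most two,
\[
h=\log|\al|\geq\frac12\log\frac{1+\sqrt5}{2}>0.24 .
\]

Schinzel \cite{Sch} proved that $Q_{n}>1$ once $n$ exceeds an absolute constant,
and Stewart \cite{St77b} made the constant explicit. Voutier \cite{V} reduced it
to $30\,030$. Bilu, Hanrot and Voutier \cite{BHV} then reached the optimal value
$30$. Primitive divisors are congruent to $\pm1$ modulo $n$, so their theorem
gives $Q_{n}\geq n-1$ for $n>30$.

Far more should be true. The $abc$ conjecture predicts that, for a fixed
sequence, $\log Q_{n}$ is of order $\varphi(n)$ (compare \cite{RW}). The obstacle
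is that a primitive divisor might divide $u_{n}$ to a very high power. The lower
bounds for $\log Q_{n}$ which Stewart \cite{St83} obtained from linear forms in
logarithms are of order at most $\log^{2}n$. In \cite{St13} he bounded the
exponent of a large primitive divisor $p$ by
$p\exp(-c\log p/\log\log p)\,h\log n$, with $c>0$. He deduced that $u_{n}$ has a
primitive divisor above $n\exp(\log n/(104\log\log n))$ when $n$ is large in
terms of the sequence; see also \cite{BGH}. Recently Jaswal \cite{J} bounded these
exponents on average over $p$, and found a primitive divisor of size at least
$n^{3/2-\varepsilon}$ for almost all $n$.

We prove the following.

\begin{theorem}
\label{thm:main}
For every Lucas or Lehmer sequence and every $n>30$,
\[
\log Q_{n}\geq\frac{\varphi(n)}{4\cdot10^{6}\log^{2}n}.
\]
\end{theorem}

The range of $n$ cannot be enlarged, because there are sequences with
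$Q_{30}=1$. Also $Q_{n}$ divides the cyclotomic value $\Phi_{n}(\al,\be)$, so
$\log Q_{n}\leq\varphi(n)\log(2|\al|)$. Hence $Q_{n}=\exp\left(n^{1-o(1)}\right)$
for each fixed sequence.

The main tool is a bound for the exponent of a primitive divisor $p$ which does
not involve $p$.

\begin{theorem}
\label{thm:mult}
Let $n\geq3$ and let $p$ be a primitive divisor of the $n$-th element $u_{n}$ of
a Lucas or Lehmer sequence. Then
\[
\ord_{p}u_{n}\leq2\cdot10^{6}\,h\log^{2}n .
\]
\end{theorem}

\begin{corollary}
\label{cor}
{\rm (i)} For $n>30$, the greatest square-free factor of $u_{n}$ is at least
$\exp\left((n-278)/(4\cdot10^{6}\log^{2}n)\right)$.

\noindent
{\rm (ii)} There is an effective absolute constant $c>0$ such that, for $n>30$,
$u_{n}$ has a primitive divisor exceeding $c\,\varphi(n)^{2}/\log^{2}n$.

\noindent
{\rm (iii)} If $a>b\geq1$ are coprime integers and $p\nmid ab$ is an odd prime,
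then $\ord_{p}(a^{p-1}-b^{p-1})\leq2\cdot10^{6}\log a\,\log^{2}p$.
\end{corollary}

Theorem~\ref{thm:mult} is proved with an interpolation determinant, in the sense
of Laurent \cite{Lau}. Its starting point is an idea from the work of Zhang and of
Pasten on the $abc$ conjecture, as presented in \cite{P}. There, auxiliary
integers with prescribed residues enter a determinant in many variables, whose
weights reflect the depth of a congruence.

Several other ingredients are also borrowed. We translate points by roots of
unity, as in Bombieri's equivariant Thue--Siegel principle \cite{Bom}, and we use
binomial polynomials, as Fel'dman did. Non-vanishing comes from semistability, a
notion used in diophantine approximation by Faltings and W\"ustholz \cite{FW}. In
our case it is the semistability of a parabolic bundle \cite{MS}.
Proposition~\ref{prop} below is modelled on the proof of Bogomolov's inequality
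by symmetric powers; see \cite{Mor} for arithmetic surfaces.

Two features of the argument account for the strength of the result. First,
nearly all of the degree of the determinant in $\gamma$ lies in a Vandermonde
factor, which can be divided out. Second, the auxiliary polynomials of degree $l$
contribute a factor $p^{l}$ to both its size and its divisibility, so that $p$
cancels.

We have not been able to remove the factor $\log^{2}n$. Doing so would give the
true order of $\log Q_{n}$ for a fixed sequence. It would also give the lower
bound of order $\varphi(n)^{2}$ for the largest prime factor which Stewart
conjectured in \cite{St77a}. The origin of this factor is explained at the end of
Section~2.

\heading{2.}{Interpolation Determinants}

We shall deduce Theorem~\ref{thm:mult} from a general inequality.

Let $K\subset\bbC$ be a number field and let $m\geq2$. For $1\leq a\leq N$ we are
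given a point $x_{a}\in K$, a vector $v_{a}\in\cO_{K}^{m}$ and a rational weight
$\eta_{a}>0$. The points need not be distinct. Put $A=\sum_{a}\eta_{a}$. Let
$\hgt({\bf x})$ be the absolute logarithmic height of $(1:x_{1}:\cdots:x_{N})$,
and let $\|v_{a}\|$ be the largest Euclidean norm of a conjugate of $v_{a}$.

For $x\in K$ and $\theta\geq0$, let $W(x,\theta)\subset\bbC^{m}$ be the span of
the $v_{a}$ with $x_{a}=x$ and $\eta_{a}>\theta$. For a subspace $S$ of
$\bbC^{m}$ put
\[
w(S)=\sum_{x}\int_{0}^{\infty}\dim\left(S\cap W(x,\theta)\right)d\theta .
\]

\begin{proposition}
\label{prop}
Let $p$ be a prime, $V$ a positive integer and $g_{1},\ldots,g_{N}$ non-negative
real numbers. Assume the following.

\noindent
{\rm (A)} For each $x$, the vectors $v_{a}$ with $x_{a}=x$ are linearly
independent.

\noindent
{\rm (B)} $A\leq m$, and $w(S)\leq(A/m)\dim S$ for every subspace $S$ of
$\bbC^{m}$.

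\noindent
{\rm (C)} For every valuation $\ord$ of $K$ with $\ord p=1$, the $x_{a}$ are
integral, and each $\ord(x_{a}-x_{b})$ is either $0$ or at least $V$. Write
$a\sim b$ in the second case. Each class for $\sim$ has at most $m$ elements, and
there are vectors $f_{1},\ldots,f_{N}\in K^{m}$, integral at $\ord$, such that
\[
v_{a}=\sum_{b\sim a}c_{ab}f_{b},\qquad c_{ab}\in K,\qquad
\ord c_{ab}\geq g_{a}+V(\eta_{a}-\eta_{b}).
\]

Then
\begin{equation}
\label{eq:prop}
\sum_{a}\eta_{a}\left(g_{a}\log p-\log\|v_{a}\|\right)
\leq\frac{A^{2}}{2m}\left(\hgt({\bf x})+\log N\right)
+\log(eN)\sum_{a}\eta_{a}^{2}.
\end{equation}
\end{proposition}

\heading{2.1.}{Proof of Proposition \ref{prop}}

Let $M$ be an integer tending to infinity. All the other data are fixed, and the
$O$ and $o$ terms may depend on them. We identify a vector with a linear form in
$Y_{1},\ldots,Y_{m}$. The letter $\lambda$ denotes an element of
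$\bbZ_{\geq0}^{m}$ whose coordinates have sum $|\lambda|=M$. Put
\[
H=\binom{M+m-1}{m-1},\qquad
\Omega=\frac{HM^{2}}{m(m+1)},\qquad
T=\left\lfloor\frac{AM}{m}\right\rfloor+N+1 .
\]
There are $H$ vectors $\lambda$, and their first and second moments are
\begin{equation}
\label{eq:moments}
\sum_{\lambda}\lambda_{1}=\frac{HM}{m},\qquad
\sum_{\lambda}\lambda_{1}^{2}=2\Omega+o(\Omega),\qquad
\sum_{\lambda}\lambda_{1}\lambda_{2}=\Omega+o(\Omega).
\end{equation}
Note that any term $O(HM\log M)$ is $o(\Omega)$.

\heading{2.1.1.}{The determinant}

Let $D_{r}(X)$ be the vector $\left(\binom{t}{r}X^{t-r}\right)_{0\leq t<T}$, the
entries with $t<r$ being zero. It represents the functional
$f\mapsto f^{(r)}(X)/r!$ on polynomials of degree less than $T$.

With indeterminates $X_{1},\ldots,X_{N}$, we form the matrix with rows
\begin{equation}
\label{eq:rows}
D_{r}(X_{a})\otimes v_{a}^{k}Y^{\kappa},\qquad
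k=\lfloor r/\eta_{a}\rfloor+1 .
\end{equation}
Here $1\leq a\leq N$, $r$ is an integer with $0\leq r<\eta_{a}M$, and $Y^{\kappa}$
runs through the monomials of degree $M-k$. The columns are indexed by the pairs
$(t,\lambda)$. The entry of (\ref{eq:rows}) in column $(t,\lambda)$ is
$\binom{t}{r}X_{a}^{t-r}$ times the coefficient of $Y^{\lambda}$ in
$v_{a}^{k}Y^{\kappa}$.

Setting $\lambda=\kappa+(k,0,\ldots,0)$ matches the rows of index $a$ with the
pairs $(r,\lambda)$ for which $0\leq r<\eta_{a}\lambda_{1}$. So there are
$\sum_{\lambda}\lceil\eta_{a}\lambda_{1}\rceil$ such rows. Summing over them and
using (\ref{eq:moments}), we find that
\begin{equation}
\label{eq:rowsums}
\begin{gathered}
\sum r=\eta_{a}^{2}\Omega+o(\Omega),\qquad
\sum k=\eta_{a}\Omega+o(\Omega),\\
\sum(M-k)=m\eta_{a}\Omega+o(\Omega).
\end{gathered}
\end{equation}

The total number of rows lies between $HAM/m$ and $H(AM/m+N)$. A maximal minor
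$\Theta$ therefore uses all the rows and omits $O(H)$ of the $HT$ columns.
Summing over the columns of $\Theta$, we have
\begin{equation}
\label{eq:colsum}
\sum t\leq\frac{HT^{2}}{2}=\frac{m+1}{2m}A^{2}\Omega+o(\Omega).
\end{equation}
Every estimate below is uniform in the choice of these columns.

We next describe a change of rows. Put
\[
e_{ab}=\sum_{\lambda}\lceil\eta_{a}\lambda_{1}\rceil
\lceil\eta_{b}\lambda_{2}\rceil=\eta_{a}\eta_{b}\Omega+o(\Omega).
\]
Let $\Gamma$ be a set of indices whose vectors are linearly independent, and
extend these vectors to a basis $B$. Write $B^{\lambda}$ for the monomials of
degree $M$ in this basis, and $\lambda(a)$ for the exponent of $v_{a}$ in
$B^{\lambda}$. Invertible row operations which do not involve the $X_{a}$ turn
the rows of index $a\in\Gamma$ into
\[
D_{r}(X_{a})\otimes B^{\lambda},\qquad
0\leq r<r_{a}(\lambda):=\lceil\eta_{a}\lambda(a)\rceil .
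\]

Fix $\lambda$. List the nodes $X_{a}$, $a\in\Gamma$, with $X_{a}$ repeated
$r_{a}(\lambda)$ times in succession. Let $\Delta_{r,\lambda}$ be the divided
difference functional on the first $r+1$ nodes. Its entries are polynomials in
the nodes, and it becomes $D_{r}(x)$ when they all equal $x$. By Newton's
interpolation formula, the $D_{r}(X_{a})$ are obtained from the
$\Delta_{r,\lambda}$ by a triangular matrix with determinant
$\pm\prod_{a<b}(X_{a}-X_{b})^{r_{a}(\lambda)r_{b}(\lambda)}$. Hence
\begin{equation}
\label{eq:newton}
\Theta=c\,\Theta^{*}\prod_{\substack{a<b\\ a,b\in\Gamma}}(X_{a}-X_{b})^{e_{ab}},
\end{equation}
where $c\neq0$ does not involve the $X_{a}$. Here $\Theta^{*}$ is the
corresponding minor of the matrix in which the rows with index in $\Gamma$ are
replaced by
\[
\Delta_{r,\lambda}\otimes B^{\lambda},\qquad
0\leq r<\sum_{a\in\Gamma}r_{a}(\lambda).
\]

\begin{lemma}
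\label{lem:factor}
For each maximal minor $\Theta$, the quotient
\[
\Xi=\Theta\Big/\prod_{a<b}(X_{a}-X_{b})^{e_{ab}}
\]
lies in $\cO_{K}[X_{1},\ldots,X_{N}]$. If it is not zero, it is homogeneous of
degree $\delta\leq A^{2}\Omega/(2m)+o(\Omega)$.
\end{lemma}

\begin{proof}
Regard the coordinates of the $v_{a}$ as indeterminates for the moment. Any two
of the vectors are then independent, so (\ref{eq:newton}) applies to each pair
$\Gamma$. By Gauss's lemma, $\Xi$ is a polynomial over $\bbZ$ in all the
variables, and we may specialise the $v_{a}$.

The minor $\Theta$ is homogeneous in the $X_{a}$ of degree $\sum t-\sum r$. By
(\ref{eq:rowsums}) and (\ref{eq:colsum}),
\[
\frac{\delta}{\Omega}\leq\frac{m+1}{2m}A^{2}-\sum_{a}\eta_{a}^{2}
-\sum_{a<b}\eta_{a}\eta_{b}+o(1)
=\frac{A^{2}}{2m}-\frac12\sum_{a}\eta_{a}^{2}+o(1).\qedhere
\]
\end{proof}

\heading{2.1.2.}{Non-vanishing}

\begin{lemma}
\label{lem:nonzero}
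There is a maximal minor for which $\Xi(x_{1},\ldots,x_{N})\neq0$.
\end{lemma}

\begin{proof}
In this proof $x$ runs through the distinct points among the $x_{a}$. Apply
(\ref{eq:newton}) to each of the sets $\Gamma_{x}=\{a:x_{a}=x\}$, as (A) allows,
and call the basis used $B_{x}$. Cancel the factors $X_{a}-X_{b}$ which arise, and
then put $X_{a}=x_{a}$. This reduces the lemma to the linear independence of the
vectors
\begin{equation}
\label{eq:limitrows}
D_{r}(x)\otimes B_{x}^{\lambda},\qquad
0\leq r<\sum_{a\in\Gamma_{x}}\lceil\eta_{a}\lambda(a)\rceil .
\end{equation}

Let $q$ be a common denominator of the $\eta_{a}$. Let $\pi:C\to\bbP^{1}$ be the
smooth projective curve obtained by adjoining $\prod_{x}(X-x)^{1/q}$ to
$\bbC(X)$. This cover is cyclic of degree $q$ and totally ramified over each $x$.
Let $\tau_{x}$ be a local parameter at the point over $x$.

Let $\cG\supset\cO_{C}^{m}$ be the vector bundle obtained by adjoining, at the
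point over each $x$, the local sections $\tau_{x}^{-q\eta_{a}}v_{a}$ for
$a\in\Gamma_{x}$. It has rank $m$ and degree $qA$. We claim that $\cG$ is
semistable.

Suppose not. Its maximal destabilising subbundle $\cG'$ is unique, and so is
stable under the Galois group of $\pi$. By Galois descent, $\cG'$ has the same
generic fibre as $\pi^{*}G$ for some subbundle $G$ of $\cO_{\bbP^{1}}^{m}$. Let
$G$ have rank $\rho$ and degree $-d$. Then $G$ is a sum of line bundles
$\cO(-d_{i})$, with $d_{i}\geq0$ and $\sum d_{i}=d$. The $i$-th of these is given
by a vector of polynomials of degree at most $d_{i}$. The coefficient vectors of
these polynomial vectors span a subspace $S\subset\bbC^{m}$ of dimension at most
$\rho+d$, and $S$ contains every fibre of $G$.

Consider a local section of $\cG'$ with a pole of order $j\geq1$ over $x$. Its
leading coefficient lies in $S$, and also in the span of those $v_{a}$,
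$a\in\Gamma_{x}$, with $q\eta_{a}\geq j$. Filtering by the order of the pole, we
see that $\cG'/\pi^{*}G$ has length at most $q\,w(S)$. By (B),
\[
\deg\cG'\leq-qd+\frac{qA}{m}(\rho+d)\leq\frac{qA}{m}\rho .
\]
So $\cG'$ does not destabilise $\cG$, and the claim follows.

In characteristic zero, symmetric powers of a semistable bundle on a curve are
semistable \cite[Section~6.4]{Laz}. Thus ${\rm Sym}^{M}\cG$ has no invertible
subsheaf of degree greater than $qAM/m$.

Now take a linear relation among the vectors (\ref{eq:limitrows}), with
coefficients $c_{x,r,\lambda}$, and put
\[
\Psi(X)=\sum_{x,r,\lambda}\frac{c_{x,r,\lambda}B_{x}^{\lambda}}{(X-x)^{r+1}} .
\]
Since $(X-x)^{-r-1}=\sum_{t}\binom{t}{r}x^{t-r}X^{-t-1}$, the relation says that
$\Psi$ vanishes to order at least $T+1$ at infinity.

Let $\Psi_{1}=\Psi\prod_{a}(X-x_{a})$. When $\Psi_{1}$ is written in terms of the
basis $B_{x}$, the coefficient of $B_{x}^{\lambda}$ has a pole of order at most
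$\sum_{a\in\Gamma_{x}}\eta_{a}\lambda(a)$ at $x$. Hence $\Psi_{1}$ is a global
section of ${\rm Sym}^{M}\cG$. It vanishes on the divisor
$(T+1-N)\pi^{*}(\infty)$, whose degree exceeds $qAM/m$. Therefore $\Psi_{1}=0$,
and all the $c_{x,r,\lambda}$ are zero.
\end{proof}

From now on we fix such a minor and write $\xi=\Xi(x_{1},\ldots,x_{N})$.

\heading{2.1.3.}{The archimedean places}

\begin{lemma}
\label{lem:arch}
In every embedding of $K$ into $\bbC$,
\[
\log|\xi|\leq\delta\log\left(N\max_{a}(1,|x_{a}|)\right)
+\Omega\sum_{a}\left(\eta_{a}\log\|v_{a}\|+\eta_{a}^{2}\log(eN)\right)+o(\Omega).
\]
\end{lemma}

\begin{proof}
We first bound $\Theta$ when all $|X_{a}|=1$. Give the forms of degree $M$ the
inner product for which the $Y^{\lambda}$ are orthogonal, with squared norm
$\lambda!=\lambda_{1}!\cdots\lambda_{m}!$. It is invariant under unitary
substitutions.

In the rows of index $a$, we may replace the $Y^{\kappa}$ by the monomials in an
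orthonormal basis whose first vector is proportional to $v_{a}$. This does not
change $|\Theta|$. The form in the row matched with $(r,\lambda)$ then has norm
at most $\|v_{a}\|^{k}\sqrt{\lambda!}$. Moreover
$\binom{t}{r}N^{-r}\leq(1+1/N)^{t}\leq e^{t/N}$.

Multiply column $(t,\lambda)$ by $e^{-t/N}\sqrt{\lambda!}$. Hadamard's inequality
gives
\[
\log|\Theta|\leq
\sum_{\rm rows}\left(r\log N+k\log\|v_{a}\|+\frac{\log(T\lambda!)}{2}\right)
+\sum_{\rm columns}\left(\frac{t}{N}-\frac{\log\lambda!}{2}\right).
\]

By symmetry,
$\sum_{\lambda}\lambda_{1}\log\lambda!=(M/m)\sum_{\lambda}\log\lambda!$. So the
sum of $\log\lambda!$ over the rows is
$(AM/m)\sum_{\lambda}\log\lambda!+O(HM\log M)$. The same is true of the sum over
the columns, since only $O(H)$ of them are omitted. These two sums therefore
cancel up to $o(\Omega)$, and the terms $\log T$ also contribute $o(\Omega)$.

Using (\ref{eq:rowsums}), (\ref{eq:colsum}) and $A^{2}\leq N\sum\eta_{a}^{2}$, we
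obtain
\begin{equation}
\label{eq:torus}
\log|\Theta|\leq
\Omega\sum_{a}\left(\eta_{a}\log\|v_{a}\|+\eta_{a}^{2}\log(eN)\right)+o(\Omega).
\end{equation}

Each $X_{a}-X_{b}$ has Mahler measure one. Hence the right-hand side of
(\ref{eq:torus}) also bounds the logarithm of the Mahler measure
${\mathcal M}(\Xi)$. Apply Mahler's inequality for coefficients to one variable
at a time. As $\Xi$ is homogeneous, it shows that the coefficient of
$X_{1}^{i_{1}}\cdots X_{N}^{i_{N}}$ has absolute value at most
${\mathcal M}(\Xi)\,\delta!/(i_{1}!\cdots i_{N}!)$. Thus
$|\xi|\leq{\mathcal M}(\Xi)\left(\sum|x_{a}|\right)^{\delta}$, and the lemma
follows.
\end{proof}

\heading{2.1.4.}{The places above $p$}

\begin{lemma}
\label{lem:padic}
For every valuation $\ord$ of $K$ with $\ord p=1$,
\[
\ord\xi\geq\Omega\sum_{a}\eta_{a}g_{a}+o(\Omega).
\]
\end{lemma}

\begin{proof}
Let $R\subset K$ be the valuation ring. For each class $\Gamma$ of the relation
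$\sim$, choose one of its points $x_{\Gamma}$. Substitute
$X_{a}=x_{\Gamma}+p^{V}Z_{a}$ for $a\in\Gamma$, and extend $\ord$ to polynomials
in the indeterminates $Z_{a}$ by the Gauss valuation. The $x_{a}$ are obtained by
specialising the $Z_{a}$ in $R$, so
\begin{equation}
\label{eq:gauss}
\ord\xi\geq\ord\Xi
=\ord\Theta-V\sum_{\Gamma}\sum_{\substack{a<b\\ a,b\in\Gamma}}e_{ab}.
\end{equation}

Fix a class $\Gamma$, and let $\omega_{\Gamma}$ be the least valuation of a
maximal minor of the submatrix formed by its rows. Row and column operations
which are invertible over $R$ do not alter $\omega_{\Gamma}$. We may therefore
translate the variable so that $x_{\Gamma}=0$. We may also apply one element of
${\rm GL}_{m}(R)$ to all the $v_{a}$ and $f_{a}$; row operations then restore the
shape (\ref{eq:rows}).

Write $\Gamma=\{b_{1},b_{2},\ldots\}$ in order of decreasing weight. We may thus
assume that $f_{b_{i}}\in RY_{1}+\cdots+RY_{i}$. Put $c_{i}=V\eta_{b_{i}}$ for
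$i\leq\#\Gamma$, and $c_{i}=0$ for $\#\Gamma<i\leq m$. Let $|c|=\sum c_{i}$. The
formula
\[
\nu\Big(\sum_{\kappa}z_{\kappa}Y^{\kappa}\Big)
=\min_{\kappa}\left(\ord z_{\kappa}+c\cdot\kappa\right)
\]
defines a valuation on $K[Y_{1},\ldots,Y_{m}]$. It satisfies
$\nu(f_{b})\geq V\eta_{b}$ for $b\in\Gamma$. By (C),
$\nu(v_{a})\geq g_{a}+V\eta_{a}$ for $a\in\Gamma$.

It follows that the entry of (\ref{eq:rows}) in column $(t,\lambda)$ has
valuation at least
\[
\left\{k(g_{a}+V\eta_{a})+c\cdot\kappa-Vr\right\}
+\left\{Vt-c\cdot\lambda\right\}.
\]
The first bracket depends only on the row and the second only on the column.

For fixed $a$ and $r$, the mean of $c\cdot\kappa$ is $|c|(M-k)/m$. So, by
(\ref{eq:rowsums}), the sum of the first bracket over the rows of index $a$ is
$\eta_{a}(g_{a}+|c|)\Omega+o(\Omega)$. By (\ref{eq:moments}), the sum of the
second bracket over any set of columns is at least
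\[
-\sum_{\lambda}\left(\frac{(c\cdot\lambda)^{2}}{2V}+O(M)\right)
=-\frac{|c|^{2}+\sum c_{i}^{2}}{2V}\,\Omega+o(\Omega).
\]
Since $|c|=V\sum_{a\in\Gamma}\eta_{a}$, these estimates give
\begin{align*}
\omega_{\Gamma}
&\geq\Omega\sum_{a\in\Gamma}\eta_{a}g_{a}
+\frac{|c|^{2}-\sum c_{i}^{2}}{2V}\,\Omega+o(\Omega)\\
&=\Omega\sum_{a\in\Gamma}\eta_{a}g_{a}
+V\sum_{\substack{a<b\\ a,b\in\Gamma}}e_{ab}+o(\Omega).
\end{align*}
Laplace's expansion shows that $\ord\Theta\geq\sum_{\Gamma}\omega_{\Gamma}$. The
lemma now follows from (\ref{eq:gauss}).
\end{proof}

\heading{2.1.5.}{Conclusion of the proof}

At a finite place $v$ not above $p$, Lemma~\ref{lem:factor} gives
$|\xi|_{v}\leq\max_{a}(1,|x_{a}|_{v})^{\delta}$. We combine this with
Lemmas~\ref{lem:arch} and~\ref{lem:padic} in the product formula for $\xi\neq0$,
and find that
\[
\Omega\sum_{a}\eta_{a}\left(g_{a}\log p-\log\|v_{a}\|\right)
\leq\delta\left(\hgt({\bf x})+\log N\right)
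+\Omega\log(eN)\sum_{a}\eta_{a}^{2}+o(\Omega).
\]
Insert the bound for $\delta$ from Lemma~\ref{lem:factor}, divide by $\Omega$ and
let $M\to\infty$. This proves (\ref{eq:prop}).

\heading{2.2.}{Proof of Theorem \ref{thm:mult}}

Put $V=\ord_{p}u_{n}$. Let $\ord$ be any valuation of the field of algebraic
numbers with $\ord p=1$. The algebraic integers $\al$ and $\be$ are coprime, and
$\ord(\al^{n}-\be^{n})>0$, so both are units at $\ord$. By the definition of a
primitive divisor, $\al^{2}-\be^{2}$ is a unit too. It follows that the residue
of $\gamma$ has order exactly $n$, and that
\begin{equation}
\label{eq:depth}
\ord(\gamma^{n}-1)=V .
\end{equation}
As $\gamma+\gamma^{-1}$ is rational, the residue of $\gamma^{p}$ is that of
$\gamma^{\pm1}$. So $p\equiv\pm1\pmod n$.

Since (\ref{eq:depth}) holds at all places above $p$, Liouville's inequality
gives $V\log(n-1)\leq nh+\log2\leq(n+3)h$. One checks that
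\begin{equation}
\label{eq:small}
n+3<2\cdot10^{6}\log(n-1)\log^{2}n\qquad\text{for }3\leq n<e^{24}.
\end{equation}
This proves the theorem for such $n$.

From now on $n>e^{24}$. We put
\[
s=\lceil\log n\rceil,\qquad L=30s,\qquad m=ns,
\]
and note that $n\geq sL^{3}$. In particular $L<p$. Since $s\leq(25/24)\log n$, it
is enough to derive a contradiction from the assumption that
\begin{equation}
\label{eq:assume}
V>2000\,hL^{2}.
\end{equation}

\heading{2.2.1.}{The choice of points and vectors}

Let $\zeta$ be a primitive $n$-th root of unity and let $K=\bbQ(\gamma,\zeta)$.
For $0\leq j<n$, the number $\gamma^{j}+\gamma^{-j}$ is rational and
$p$-integral. Define the integer $y_{j}$ by
\[
y_{j}\equiv\gamma^{j}+\gamma^{-j}\pmod p,\qquad0\leq y_{j}<p .
\]
Since $\gamma$ has order $n$ in the residue field, no integer occurs more than
twice among the $y_{j}$.

We index the $m$ coordinates of $K^{m}$ by the pairs
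\[
(j,y),\qquad0\leq j<n,\qquad y\in\{y_{j},\,y_{j}+p,\ldots,\,y_{j}+(s-1)p\}.
\]
The indices $a$ of Proposition~\ref{prop} will be the triples $(l,i,k)$, where
$l\geq0$ and $i$ are integers with $2l+|i|<2L$, and $k\in\bbZ/n\bbZ$. For
$a=(l,i,k)$ we take
\[
x_{a}=\gamma^{i}\zeta^{k},\qquad
v_{a}=\left(\binom{y}{l}\zeta^{jk}\right)_{(j,y)},\qquad
\eta_{a}=\frac{2L-2l-|i|}{V},\qquad g_{a}=l .
\]
Distinct pairs $(i,k)$ give distinct points, because $\gamma$ is not a root of
unity.

There are at most $3L^{2}$ pairs $(l,i)$, so $N\leq3L^{2}n$. Hence
\begin{equation}
\label{eq:sizes}
\log(eN)\leq2s,\qquad\log m\leq2s,\qquad\hgt({\bf x})\leq4Lh .
\end{equation}

The total weight of the indices with a given $l$ is $4n(L-l)^{2}/V$. Put
\[
\sigma=\sum_{l=0}^{L-1}(L-l)^{2},\qquad\text{so that}\qquad
\frac{L^{3}}{3}\leq\sigma\leq\frac{L^{3}}{2}.
\]
Then $A=4n\sigma/V$. Using (\ref{eq:assume}) and $h>0.24$, we get
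\begin{equation}
\label{eq:A}
\frac{A}{m}\leq\frac{60L^{2}}{V}<1 .
\end{equation}
We also have
\begin{equation}
\label{eq:mean}
\frac1A\sum_{a}\eta_{a}g_{a}=\frac1\sigma\sum_{l=0}^{L-1}l(L-l)^{2}
=\frac{L(L-1)}{4L+2}\geq\frac{L}{5}=6s .
\end{equation}

\heading{2.2.2.}{Examination of {\rm (A)} and {\rm (B)}}

The coordinate $y$ takes more than $L$ distinct values. This gives (A). It also
allows us to identify the polynomials in $y$ of degree less than $L$ with an
$L$-dimensional subspace $P$ of $\bbC^{m}$.

The first part of (B) is contained in (\ref{eq:A}). For the second, put
$\psi(S)=w(S)-(A/m)\dim S$. This function takes finitely many values and
satisfies
\[
\psi(S+S')+\psi(S\cap S')\geq\psi(S)+\psi(S').
\]
So there is a unique largest subspace $S$ at which $\psi$ is maximal. We must
show that $\psi(S)\leq0$.

Let $Z$ be the map which multiplies the coordinate $(j,y)$ by $\zeta^{j}$. It
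sends $W(x,\theta)$ to $W(\zeta x,\theta)$, so it preserves $\psi$, and $ZS=S$.
Hence $S=\bigoplus_{j}S_{j}$, where $S_{j}$ is the projection of $S$ to the $s$
coordinates with first index $j$. Put $d=\dim(S\cap P)$.

We have $W(\gamma^{i}\zeta^{k},\theta)\subset Z^{k}P$, so $S$ meets each
$W(x,\theta)$ in dimension at most $d$. The contribution of a point to $w(S)$ is
therefore at most the sum of the weights at that point with $l<d$. Thus
\begin{equation}
\label{eq:wS}
\frac{w(S)}{A}\leq\frac1\sigma\sum_{l<d}(L-l)^{2}
\leq\min\left(\frac{d}{10s},\;1-\frac{2(L-d)}{L^{3}}\right).
\end{equation}
In particular we may assume that $d\geq1$.

Let $d'=\min(d,s)$. Choose a basis $F_{1},\ldots,F_{d}$ of $S\cap P$ with
strictly increasing degrees, so that $\deg F_{t}\leq L-d+t-1$. Consider the
polynomial
\[
F(X)=\det\left(F_{t}(X+(t'-1)p)\right)_{1\leq t,t'\leq d'} .
\]
On replacing its columns by successive differences, we see that its degree is
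exactly $\sum_{t\leq d'}(\deg F_{t}-t+1)$. Indeed, the coefficient in that degree
is a non-zero multiple of the Vandermonde determinant of the numbers
$\deg F_{t}$. So $F\neq0$ and $\deg F\leq s(L-d)$.

If $F(y_{j})\neq0$, then $\dim S_{j}\geq d'$. This condition fails for at most
$2s(L-d)$ values of $j$. As $n\geq sL^{3}$, we conclude that
\begin{equation}
\label{eq:dimS}
\frac{\dim S}{m}\geq\left(1-\frac{2(L-d)}{L^{3}}\right)\frac{d'}{s}.
\end{equation}
Compare (\ref{eq:dimS}) with the first term of the minimum in (\ref{eq:wS}) if
$d<s$, and with the second if $d\geq s$. In both cases $\psi(S)\leq0$, so (B)
holds.

\heading{2.2.3.}{Examination of {\rm (C)}}

Let $\ord$ be a valuation of $K$ with $\ord p=1$. The $n$-th roots of unity have
distinct residues, since $p\nmid n$. By (\ref{eq:depth}), there is an integer $c$
with $\ord(\gamma-\zeta^{c})=V$. Then $x_{a}\equiv\zeta^{k+ci}\pmod{p^{V}}$ for
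$a=(l,i,k)$.

So the condition on the differences $x_{a}-x_{b}$ holds, and the classes are the
sets on which $k+ci$ is constant modulo $n$. Each class has at most
$3L^{2}\leq m$ elements.

Define two functions of the coordinate $(j,y)$ by
\[
\chi=\zeta^{cj},\qquad z=\frac{y-\chi-\chi^{-1}}{p}.
\]
The values of $z$ are integral at $\ord$, by the choice of $y_{j}$. For
$a=(l,i,k)$ we take $f_{a}=\left(z^{l}\zeta^{jk}\right)_{(j,y)}$.

Since $l<p$, the coefficients of $\binom{y}{l}$ are $p$-integral. Substituting
$y=pz+\chi+\chi^{-1}$, we write $v_{a}$ as a $p$-integral linear combination of
the vectors
\[
p^{l'}z^{l'}\chi^{-t}\zeta^{jk}=p^{l'}f_{b},\qquad b=(l',\,i+t,\,k-ct),
\]
where $0\leq l'\leq l$ and $|t|\leq l-l'$. For these values,
\[
2l'+|i+t|\leq2l+|i|-(l-l').
\]
So $b$ is one of our indices, and $b\sim a$. The same inequality says that
$l'\geq g_{a}+V(\eta_{a}-\eta_{b})$. Hence (C) holds.

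\heading{2.2.4.}{Conclusion of the proof}

We have $0\leq y<sp$ and $(es)^{l}/l!\leq e^{es}$. So, by (\ref{eq:sizes}),
\[
\|v_{a}\|\leq\sqrt m\,\frac{(sp)^{l}}{l!}\leq p^{l}e^{4s-l}.
\]
Thus $g_{a}\log p-\log\|v_{a}\|\geq g_{a}-4s$. By (\ref{eq:mean}), the left-hand
side of (\ref{eq:prop}) is at least $2sA$.

For the right-hand side we use (\ref{eq:sizes}), (\ref{eq:A}), $\eta_{a}\leq2L/V$
and $h>0.24$. They show that it is at most
\[
\frac{30L^{2}A}{V}(4Lh+2s)+\frac{4LsA}{V}
=\frac{sA}{V}\left(3600hL^{2}+60L^{2}+4L\right)
<\frac{4000hL^{2}}{V}\,sA .
\]
By (\ref{eq:assume}), this is less than $2sA$. This contradiction proves
Theorem~\ref{thm:mult}.

The factor $\sqrt m$ in $\|v_{a}\|$ forces $L$ to be at least of order $\log n$,
and our bound for $V$ is of order $hL^{2}$. This is the source of the factor
$\log^{2}n$ in both theorems.

\heading{3.}{Preliminaries to the Proof of Theorem \ref{thm:main}}

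We need a lower bound for the product of the primitive divisors when they are
counted with multiplicity. The argument is the classical one of \cite{Sch},
\cite{St77b} and \cite{V}.

\begin{lemma}
\label{lem:lfl}
If $n>e^{24}$ and $1\leq d\leq n$, then
\[
-1250\,h\log^{2}n\leq\log|1-\gamma^{d}|\leq\log2 .
\]
\end{lemma}

\begin{proof}
The upper bound holds because $|\gamma|\leq1$. If $\gamma$ is real, Liouville's
inequality gives $\log|1-\gamma^{d}|\geq\log(1-|\gamma|)\geq-2h-2\log2$, which is
more than we need.

Otherwise $|\gamma|=1$, and $\gamma_{1}=\gamma^{17}$ is quadratic with
$\hgt(\gamma_{1})=17h>4$. For such a number, Theorem~2(ii) of \cite{V} states
that any non-zero $\Lambda=b_{1}i\pi-b_{2}\log\gamma_{1}$, with
$b_{1},b_{2}\in\bbZ$ and the principal value of the logarithm, satisfies
\[
\log|\Lambda|>-72.8\,\hgt(\gamma_{1})\log^{2}\max(2,|b_{1}|,|b_{2}|).
\]
Take $b_{2}=d$, and choose an even $b_{1}$ for which $|\Lambda|\leq\pi$. Then
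$|b_{1}|\leq n+1$, and $\Lambda\neq0$ since $\gamma$ is not a root of unity.
Moreover $17|1-\gamma^{d}|\geq|1-\gamma_{1}^{d}|\geq2|\Lambda|/\pi$. Hence
\[
\log|1-\gamma^{d}|\geq-1238\,h\log^{2}(n+1)-3.3,
\]
and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:mass}
If $n>e^{24}$, then
\[
\sum_{p\mid Q_{n}}(\ord_{p}u_{n})\log p\geq\frac12\varphi(n)h .
\]
\end{lemma}

\begin{proof}
The integer $\Phi_{n}(\al,\be)$ divides $u_{n}$. For $n>12$, it is, up to sign,
a product of powers of primitive divisors and at most one further prime, which
divides $n$ and occurs to the first power (see \cite[Lemma~6]{St77a} and
\cite[Section~2]{BHV}). So the sum is at least
$\log|\Phi_{n}(\al,\be)|-\log n$. Now
\[
\log|\Phi_{n}(\al,\be)|=\varphi(n)h+\sum_{d\mid n}\mu(n/d)\log|1-\gamma^{d}| .
\]

Let $\omega(n)$ be the number of distinct prime factors of $n$. Each sign of
$\mu(n/d)$ occurs $2^{\omega(n)-1}$ times, so Lemma~\ref{lem:lfl} yields
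\[
\log|\Phi_{n}(\al,\be)|-\log n\geq
\left(\varphi(n)-630\cdot2^{\omega(n)}\log^{2}n\right)h .
\]
For primes $q\geq23$ we have $2q/(q-1)<q^{1/4}$. Therefore, with $q$ running over
primes,
\[
\frac{2^{\omega(n)}n}{\varphi(n)}=\prod_{q\mid n}\frac{2q}{q-1}
\leq n^{1/4}\prod_{q\leq19}\frac{2q^{3/4}}{q-1}<27n^{1/4}.
\]
It remains to observe that $630\cdot27\,n^{-3/4}\log^{2}n<1/2$ for $n>e^{24}$.
\end{proof}

\heading{4.}{Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}

If $30<n<e^{24}$, then $u_{n}$ has a primitive divisor by \cite{BHV}. So
$Q_{n}\geq n-1$, and Theorem~\ref{thm:main} follows from (\ref{eq:small}).

If $n>e^{24}$, then Lemma~\ref{lem:mass} and Theorem~\ref{thm:mult} give
\[
\frac12\varphi(n)h\leq\sum_{p\mid Q_{n}}(\ord_{p}u_{n})\log p
\leq2\cdot10^{6}\,h\log^{2}n\,\log Q_{n}.
\]
Dividing by $h$ completes the proof of Theorem~\ref{thm:main}.

For part (i) of the corollary, note that the numbers $Q_{d}$ with $d\mid n$ and
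$d>30$ are pairwise coprime square-free divisors of $u_{n}$. We apply
Theorem~\ref{thm:main} to each of them, and use $\sum_{d\mid n}\varphi(d)=n$ and
$\sum_{d\leq30}\varphi(d)=278$.

For part (ii), let $x$ be the larger of $n^{3/2}$ and the greatest primitive
divisor of $u_{n}$. By the Brun--Titchmarsh inequality \cite{MV}, each of the
classes $\pm1$ modulo $n$ contains at most $2x/(\varphi(n)\log(x/n))$ primes up
to $x$. Hence $\log Q_{n}\leq12x/\varphi(n)$, and Theorem~\ref{thm:main} gives
\[
x\geq\frac{\varphi(n)^{2}}{5\cdot10^{7}\log^{2}n}.
\]
The right-hand side exceeds $n^{3/2}$ for all $n$ beyond an effective absolute
constant, and then $x$ is a primitive divisor. The remaining values of $n>30$ are
covered by decreasing $c$.

For part (iii), let $n$ be the order of $a/b$ modulo $p$. Since $(p-1)/n$ is
prime to $p$, we have $\ord_{p}(a^{p-1}-b^{p-1})=\ord_{p}(a^{n}-b^{n})$. If
$n\leq2$, this is at most $2\log a/\log p$. If $n\geq3$, then $p$ is a primitive
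divisor of the $n$-th element of the Lucas sequence with $\al=a$ and $\be=b$, and
Theorem~\ref{thm:mult} applies.

\setlength{\baselineskip}{5mm}

\end{document}
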